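\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spt}{\mathcal{S}\mathrm{pt}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\Corr}{\mathrm{Corr}^{\mathrm{fr}}}
\newcommand{\Cor}{\mathrm{Cor}}
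\newcommand{\DM}{\mathrm{DM}^{G,\mathrm{eff}}(k)}
\newcommand{\Lm}{\mathrm{L}_{\mathrm{mot}}}
\newcommand{\LN}{\mathrm{L}_{\mathrm{Nis}}}
\newcommand{\LA}{\mathrm{L}_{\mathbb{A}^1}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\oG}{\overline{G}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{The recognition principle in equivariant motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite group $G$ and every field of characteristic zero, we identify very effective motivic $G$-spectra with grouplike motivic $G$-spaces with framed transfers. In particular, the infinite loop space of the equivariant motivic sphere is built from framed finite $G$-schemes. The proof extends Voevodsky's homotopy invariance and cancellation theorems to all finite groups, and it shows that Bredon motivic cohomology is stably representable.

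\paragraph{Mathematics Subject Classification 2020.} Primary: 14F42, 55P91. Secondary: 55P47, 14L30.
\end{abstract}

\tableofcontents

\section{Introduction}

Segal's description of the zeroth equivariant stable stem \cite{Seg} rests on a piece of geometry: a finite $G$-set is a framed $G$-manifold of dimension zero. The same geometry describes the whole infinite loop space of the equivariant sphere. It leads to the recognition principle, by which a connective $G$-spectrum is a grouplike $G$-space with coherent transfers; see \cite{GM}. From this viewpoint tom Dieck's splitting \cite{tD} records the decomposition of a finite $G$-set into orbit types.

In motivic homotopy theory, framed zero-manifolds are replaced by Voevodsky's framed correspondences \cite{Vnotes}. Garkusha and Panin, in part with Ananyevskiy and Neshitov, used these to compute the infinite loop spaces of suspension spectra \cite{GP,GPhi,AGP,GNP}, and Elmanto--Hoyois--Khan--Sosnilo--Yakerson obtained a recognition principle \cite{EHKSY}. On the equivariant side, Hoyois developed the six operations \cite{H6}, and Gepner--Heller proved the Adams isomorphism and the tom Dieck splitting \cite{GH}. Bachmann deduced that, in the presence of finite \'etale transfers, inverting the Tate sphere $T$ inverts every representation sphere \cite{Bac}. These equivariant results describe what happens after $T$ has been inverted. The inversion itself is controlled by Voevodsky's homotopy invariance and cancellation theorems \cite{Vpst,Vcan}, and these have been extended only to special groups. For presheaves with transfers along cycles, Heller--Voineagu--{\O}stv{\ae}r \cite{HVO} proved the first when all irreducible representations of $G$ are one-dimensional, and the second when $G=\Z/2$.

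Here we treat all finite groups. For smooth $G$-schemes $X$ and $Y$, let $h^G(Y)(X)$ be the space of equivariant spans $X\leftarrow Z\to Y$ in which $Z\to X$ is finite syntomic, with a trivialization of its cotangent complex in equivariant $K$-theory. A motivic $G$-space with \emph{framed transfers} is one which is coherently functorial for such spans. The main result, proved in Theorem~\ref{thm:main}, is as follows.

\begin{theorem}[Equivariant recognition principle]\label{thm:intro}
Let $G$ be a finite group and $k$ a field of characteristic zero. The infinite loop space functor lifts to an equivalence
\[
\Spt^G(k)^{\mathrm{veff}}\xrightarrow{\ \sim\ }\Spc^{G,\fr}(k)^{\gp}
\]
from very effective motivic $G$-spectra to grouplike motivic $G$-spaces with framed transfers. For every smooth $G$-scheme $Y$ there is an equivalence of motivic $G$-spaces
\[
\Omega^\infty\Sigma^\infty Y_+\simeq \LN\bigl(\LA h^G(Y)\bigr)^{\gp}.
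\]
\end{theorem}

The left side of the last formula involves all representation spheres. The right side involves no stabilization, and each localization is applied only once. For $Y=\Spec k$ we obtain the motivic form of Segal's theorem: the endomorphism ring of the equivariant sphere is the Grothendieck ring of framed finite $G$-schemes up to cobordism (Corollary~\ref{cor:segal}).

Two features of equivariant algebraic geometry stand in the way of the known arguments. First, Voevodsky's method and its framed version fibre a variety locally in curves. As pointed out in \cite{HVO}, this cannot be done equivariantly near the origin of a representation with no one-dimensional summand. Second, a framed finite $G$-scheme is not a disjoint union of orbit types. The scheme $x^3=0$, with $\Z/2$ acting by the sign, is already an example.

We get around the first difficulty by dispensing with curves. Proposition~\ref{prop:noether} is an equivariant Noether normalization lemma: near any point, a smooth $G$-variety admits a \emph{finite} map to its tangent representation which is \'etale at that point. Transfer along this map expresses one stalk of a presheaf in terms of others, and an induction on dimension shows that vanishing can be tested on fields with a group action. This gives the first half of the next theorem.

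\begin{theorem}\label{thm:intro2}
Let $G$ and $k$ be as above.
\begin{enumerate}
\item If $F$ is an $\A^1$-invariant presheaf of abelian groups on smooth $G$-schemes, with framed transfers or with transfers in the sense of \cite{HVO}, then $H^n_{\mathrm{Nis}}(-,F)$ is $\A^1$-invariant for all $n$.
\item For every representation $V$, the functor $T^V\otimes-$ is fully faithful on motivic $S^1$-spectra with framed transfers and on effective equivariant motives.
\end{enumerate}
\end{theorem}

The second difficulty is dealt with by an algebraic substitute for equivariant transversality, Theorem~\ref{thm:phi}. It says that, modulo schemes without $N$-fixed points, a framed $G$-scheme is equivalent to its $N$-fixed locus. We identify the quotient with a space of germs along the fixed locus, and we contract these germs by three explicit homotopies. The use of quasi-finite supports to describe such a quotient is borrowed from \cite{GNP}, and the comparison of equations with framings follows the pattern of \cite[\S2]{EHKSY}.

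With these two ingredients, the isotropy filtrations of \cite{GH} and Bachmann's theorem reduce cancellation and the recognition principle to the trivial group, over finitely generated extensions of $k$. The theorems for the trivial group are inputs and are not reproved. They are also the reason for the assumption on the characteristic; see Remark~\ref{rem:char}.

\paragraph{Outline:} Section~\ref{sec:fr} sets up equivariant framed transfers and states the results we use. Section~\ref{sec:hi} proves the homotopy invariance theorem. Section~\ref{sec:phi} computes geometric fixed points. Section~\ref{sec:can} proves cancellation and treats Bredon motivic cohomology. The recognition principle is proved in Section~\ref{sec:rec}.

\paragraph{Notation:} Throughout, $k$ is a field of characteristic zero and $G$ is a finite group. We write $\Sm^G$ for smooth quasi-projective $G$-schemes over $k$, with the equivariant Nisnevich topology of \cite[\S2.3]{GH}. We write $\rho=\rho_G$ for the regular representation, $T^V=V/(V-0)$, and $\Omega_{T^V}$ for the right adjoint of $T^V\otimes-$. The functor $\LA$ is $F\mapsto|F(-\times\Delta^\bullet)|$. For a normal subgroup $N$ we put $\oG=G/N$ and write $\pi\colon G\to\oG$ for the quotient map. The group completion of a commutative monoid is regarded as a space or as a connective spectrum, according to context.

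\section{Equivariant framed correspondences}\label{sec:fr}

\subsection{Equivariant geometry}

Presheaves are extended to essentially smooth $G$-schemes by filtered colimits. If $x$ is a point of $X\in\Sm^G$ with set-theoretic stabilizer $H$, put $X^h_{Gx}=G\times_H\Spec\OO^h_{X,x}$. We call these \emph{local $G$-schemes}. They are a conservative family of points for the Nisnevich topology, which is defined by a bounded cd-structure \cite[\S3]{HVO}. So equivalences of sheaves of spectra can be checked on stalks.

A \emph{$G$-field} is a local $G$-scheme of dimension zero. It has the form $G\times_H\Spec K$, where $K$ is a finitely generated extension of $k$ with an action of $H$, not necessarily faithful. A \emph{representation over $K$} is a finite-dimensional $K$-vector space with a semilinear action, viewed as a $K$-scheme.

\begin{lemma}\label{lem:coord}
Let $x\in X$ have set-theoretic stabilizer $H$ and residue field $K$. Then $X^h_{Gx}\cong G\times_H V^h_0$ for a representation $V$ of $H$ over $K$.
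\end{lemma}

\begin{proof}
Let $(\OO,\mathfrak m)$ be the henselian local ring. By averaging, lift a separating transcendence basis of $K^H/k$ to invariant elements $t_i\in\OO$. By Hensel's lemma the finite separable extension $K/k(t)$ lifts uniquely to $\OO$, and the lift is equivariant by uniqueness. Choose an equivariant $K$-linear splitting of $\mathfrak m\to\mathfrak m/\mathfrak m^2$. It defines an equivariant map from $\Spec\OO$ to $V=(\mathfrak m/\mathfrak m^2)^\vee$. This is an isomorphism on residue fields and cotangent spaces of essentially smooth $k$-schemes, and hence on henselizations.
\end{proof}

\subsection{Framed motivic $G$-spaces and $G$-spectra}

\begin{definition}
A \emph{framing} of a syntomic $G$-map $Z\to X$ is a path from $0$ to the cotangent complex $\mathbb L_{Z/X}$ in the $K$-theory space $\KK^G(Z)$ of equivariant perfect complexes. We write $h^G(Y)(X)$ for the space of triples $(Z,\tau,g)$, where $Z$ is a finite syntomic $G$-scheme over $X$, $\tau$ is a framing, and $g\colon Z\to Y$ is a $G$-map.
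\end{definition}

These are the mapping spaces of a semiadditive symmetric monoidal $\infty$-category $\Corr(\Sm^G)$. Sums are disjoint unions, and composition forms fibre products and adds framings. Indeed, the construction of \cite[\S4]{EHKSY} applies as it stands. Its only geometric input is the functor taking a chain of morphisms to the filtered perfect complex formed by their cotangent complexes, and by functoriality a chain of $G$-maps gives a filtered equivariant complex. As there, $\Corr(\Sm^G)$ receives symmetric monoidal functors from $\Sm^G_+$ and from finite \'etale correspondences. The construction involves only the quotient stacks $[Z/G]$, so it is functorial under change of group and of base.

A \emph{framed presheaf} is a presheaf on $\Corr(\Sm^G)$ which takes finite sums to products. It is called $\A^1$-invariant, or a sheaf, if its restriction to $\Sm^G$ is. Framed presheaves of spectra are generated under colimits and shifts by the objects $h^G(Y)^{\gp}$.

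\begin{lemma}\label{lem:forget}
The localizations $\LN$, $\LA$ and $\Lm$ of framed presheaves of spectra commute with forgetting the transfers.
\end{lemma}

\begin{proof}
The forgetful functor preserves colimits and local objects. So it suffices to see that it takes the generating local equivalences to local equivalences. The map $h^G(Y\times\A^1)\to h^G(Y)$ is an $\A^1$-homotopy equivalence, by scaling the last coordinate. Let $Y'\to Y$ be a Nisnevich cover, with \v Cech nerve $Y'_\bullet$. On the stalk at a local $G$-scheme $U$, the fibre of $|h^G(Y'_\bullet)|\to h^G(Y)$ over $(Z,\tau,g)$ is the realized \v Cech nerve of the set of equivariant lifts of $g$. This set is nonempty, since $Z$ is a finite sum of schemes induced from henselian local ones. Hence the fibre is contractible.
\end{proof}

Let $\Spc^{G,\fr}(k)$ be the $\infty$-category of framed $\A^1$-invariant sheaves of spaces. Let $\T^G$ be that of $\A^1$-invariant sheaves of spectra on $\Sm^G$, and $\E^G$ that of framed $\A^1$-invariant sheaves of spectra. There is an adjunction
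\[
\gamma^*\colon\T^G\rightleftarrows\E^G\colon\gamma_*,
\]
where $\gamma^*$ is symmetric monoidal and $\gamma_*$ is conservative and preserves colimits. The image in $\E^G$ of a scheme $Y$ is $[Y]=\Lm h^G(Y)^{\gp}$. We omit $\gamma^*$ when tensoring with objects of $\T^G$.

Inverting $T^\rho$ gives an adjunction $\gamma^*\colon\Spt^G(k)\rightleftarrows\Spt^{G,\fr}(k)\colon\gamma_*$, where $\Spt^G(k)$ is the $\infty$-category of motivic $G$-spectra \cite[\S2.4]{GH}. Objects on either side are sequences $(E_n)$ with $E_n\simeq\Omega_{T^\rho}E_{n+1}$, and $\gamma_*$ is computed levelwise. It is again conservative and preserves colimits. For the trivial group over a field $K$ we write $\E(K)$, $\Spt(K)$ and $\Spt^{\fr}(K)$.

\subsection{Functoriality}\label{sub:fun}

We use three kinds of functors. Each is given by evaluation on suitable schemes, and so commutes with $\gamma_*$ and $\Omega_T$. Each also commutes with $\Lm$, since it preserves local objects and local equivalences.

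\emph{Fixed points.} A homomorphism $\phi\colon H\to G$ induces a symmetric monoidal functor $\phi^*\colon\E^G\to\E^H$. Its right adjoint is $(\phi_*E)(X)=E(\phi^{-1}X)$, where $\phi^{-1}$ restricts the action. On presheaves this formula commutes with $\LA$. It preserves stalkwise equivalences, because $\phi^{-1}$ of a local $G$-scheme is a finite sum of local $H$-schemes. In particular $\phi_*$ preserves colimits.

\emph{Restriction.} Let $\iota\colon H\to G$ be the inclusion of a subgroup. A $G$-scheme over an induced scheme is itself induced, and $\KK^G(G\times_HZ)\simeq\KK^H(Z)$. So $G\times_H-$ is both left and right adjoint to restriction on framed correspondences. Therefore
\[
(\iota^*E)(X)=E(G\times_HX),\qquad \iota_*[Y]\simeq[G\times_HY].
\]

\emph{Twisting.} Let $\Xi\to\Spec K_0$ be a $G$-torsor over a finitely generated extension of $k$. The functor $Y\mapsto(Y\times\Xi)/G$ induces a symmetric monoidal left adjoint $\xi^*$ on presheaves, with or without transfers. It satisfies
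\[
(\xi^*E)(X)=E(X\times_{K_0}\Xi).
\]
Indeed, both sides preserve colimits in $E$, and for representable $E$ the formula is descent along $\Xi$. We obtain $\xi^*\colon\E^G\to\E(K_0)$.

Now let $x=G\times_H\Spec K$ be a $G$-field. Let $N$ be the kernel of the action of $H$ on $K$, and put $K_0=K^H$. Then $\Spec K$ is an $H/N$-torsor over $K_0$, and we set
\begin{equation}\label{eq:x}
x^*=\xi^*\pi_*\iota^*,\qquad (x^*E)(X)=E\bigl(G\times_H(X\times_{K_0}\Spec K)\bigr).
\end{equation}
In particular $(x^*E)(\Spec K_0)=E(x)$.

\subsection{Recollections}

For the trivial group we need the following; see \cite[\S\S3.4--3.5]{EHKSY}, which builds on \cite{GP,GPhi,AGP,GNP}.

\begin{theorem}\label{thm:triv}
Let $K$ be a perfect field.
\begin{enumerate}
\item The sheafification of an $\A^1$-invariant framed presheaf of spectra on $\Sm_K$ is $\A^1$-invariant.
\item The functor $T\otimes-$ is fully faithful on $\E(K)$.
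\item The functor $\gamma^*\colon\Spt(K)\to\Spt^{\fr}(K)$ is an equivalence.
\end{enumerate}
\end{theorem}

For a family $\FF$ of subgroups, $\EE\FF$ is the presheaf which is a point on schemes with stabilizers in $\FF$, and empty on all others. For $N$ normal, $\FF[N]$ is the family of subgroups not containing $N$, and $\FF(N)$ is the family of those meeting $N$ trivially. Write $\tE_N$ for the cofibre of $\EE\FF[N]_+\to S^0$. It is an idempotent algebra.

\begin{theorem}[Gepner--Heller]\label{thm:GH}
Let $N$ be a normal subgroup of $G$, and put $W=\rho_G/\rho_{\oG}$.
\begin{enumerate}
\item We have $\tE_N\simeq\colim_nT^{nW}$, and $S^0\to T^W$ becomes an equivalence after tensoring with $\tE_N$.
\item The functor $\tE_N\otimes\pi^*$ is a symmetric monoidal equivalence from $\T^{\oG}$ to the $\tE_N$-modules in $\T^G$.
\item The unit of $\T^G$ has a finite filtration, each quotient of which is either \textup{(a)} induced from a proper subgroup, \textup{(b)} an $\tE_H$-module for some $1\ne H\le N$ normal in $G$, or \textup{(c)} $\EE\FF(N)_+$.
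\item If every level of $C\in\Spt^G(k)$ vanishes on free $G$-schemes, then $\EE\FF(G)_+\otimes C=0$.
\end{enumerate}
\end{theorem}

Parts (1), (2) and (4) are in \cite[\S4.3, \S3.4, \S3.1]{GH}, respectively. For (3), take the filtration by $N$-adjacent families of \cite[\S3.2]{GH}. By \cite[\S3.5]{GH}, the quotient belonging to $H\le N$ is induced from the normalizer of $H$, and it is an $\tE_H$-module if $H$ is normal. For $H=1$ it is $\EE\FF(N)_+$.

\begin{theorem}[{Bachmann \cite[Theorem 1.1]{Bac}}]\label{thm:bac}
Inverting $T$ in the $\infty$-category of motivic $G$-spaces with finite \'etale transfers yields $\Spt^G(k)$. In particular it makes every $T^V$ invertible.
\end{theorem}

The last assertion passes along symmetric monoidal left adjoints. Since $T$ is a factor of $T^\rho$, we get
\begin{equation}\label{eq:TT}
\Spt^{G,\fr}(k)\simeq\E^G[T^{-1}].
\end{equation}

\begin{remark}\label{rem:char}
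Our arguments need only that $k$ is infinite and perfect, that $|G|$ is invertible in $k$, and that the conclusions of Theorem~\ref{thm:triv} hold for all finitely generated extensions of $k$. For imperfect fields, part (1) is proved in \cite{Dru} and part (3) in \cite{Hloc}, and \cite[\S1.1]{Dru} indicates that (2) follows. We do not rely on these extensions.
\end{remark}

\section{Homotopy invariance}\label{sec:hi}

\subsection{Equivariant Noether normalization}

In this subsection $K$ is a finitely generated extension of $k$ with a $G$-action, and $V$ is a representation over $K$. Zeros of polynomial maps are taken over an algebraic closure $\overline K$.

\begin{lemma}\label{lem:poly}
For arbitrarily large $d$ there are equivariant polynomial maps $P_d,P\colon V\to V$ with the following properties.
\begin{enumerate}
\item $P_d$ is homogeneous of degree $d$, and its only zero is the origin.
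\item $P-P_d$ has degree less than $d$, $P(0)=0$, and $P$ is \'etale at each of its zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the kernel of the action on $K$. In each degree, Galois descent shows that the $G$-equivariant maps form a $K^G$-structure on the space of $N$-equivariant maps. As $K^G$ is infinite, they are Zariski dense. So it suffices to show that general $N$-equivariant maps over $\overline K$ have the stated properties. Take $d\equiv1\pmod{|N|}$ with $d>2|N|+1$.

Let $v\neq0$. Let $H\le N$ be the stabilizer of the line through $v$, acting on it by the character $\chi$, and let $V^\chi$ be the $\chi$-eigenspace of $H$. Choose a form $q$ of degree $d$ with $q(v)=1$ which vanishes on the other lines of the orbit. For $w\in V^\chi$, the equivariant map $y\mapsto\sum_{n\in N}q(n^{-1}y)\,nw$ has the value $|H|w$ at $v$. So vanishing at $v$ imposes $\dim V^\chi$ conditions on $P_d$. The lines with given $(H,\chi)$ vary in $\mathbb P(V^\chi)$, which has smaller dimension. This proves (1).

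Now put $P=P_d+R$, where $R$ is equivariant of degree at most $2|N|+1$ and $R(0)=0$. Let $v\ne0$ have stabilizer $H$ in $N$. By Hermite interpolation on $Nv\cup\{0\}$ and averaging, the pair $(P(v),dP_v)$ takes every value in $V^H\times\mathrm{End}_H(V)$ as $R$ varies. So the conditions $P(v)=0$ and $\det dP_v=0$ have codimension $\dim V^H+1$, while $v$ varies in $V^H$. Finally, $dP_0=dR_0$ is invertible for general $R$.
\end{proof}

\begin{proposition}\label{prop:noether}
Let $y\colon(W,x)\to(V,0)$ be an affine equivariant \'etale neighbourhood. After replacing $W$ by an invariant affine open neighbourhood of $x$, there is a finite $G$-map $f\colon W\to V$ over $K$ which sends $x$ to $0$ and is \'etale at $x$.
\end{proposition}

\begin{proof}
We may assume that $W$ is connected, and hence geometrically integral. By Zariski's main theorem, $W$ is open in the normalization $W'$ of $V$ in $K(W)$, which is finite over $V$. Choose $u\in\OO(W')$ vanishing on $W'-W$ but not at $x$. Replacing $u$ by the product of its conjugates, we may assume that it is invariant. Replace $W$ by $\{u\ne0\}\subseteq W'$. There is an equation
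\begin{equation}\label{eq:int}
u^r+a_1(y)u^{r-1}+\dots+a_r(y)=0
\end{equation}
with polynomials $a_i$, of degree at most $\delta$ say. Take $P$ as in Lemma~\ref{lem:poly} with $d>(r+1)\delta$, and put
\[
f=P(y)/u^{r+1}.
\]
This map is equivariant, vanishes at $x$, and is \'etale there.

To prove that $f$ is finite we may work over $\overline K$. Let $|\cdot|$ be a valuation on the function field, written multiplicatively and trivial on constants. For a vector, take the maximum over its coordinates. Suppose that $|f|\le1$. It suffices to show that $|y|\le1$ and $|u|\ge1$, for then the valuation ring contains $\OO(W')[u^{-1}]=\OO(W)$.

If $|y|>1$, then $|P(y)|=|y|^d$ because $P_d$ has no nontrivial zero, and $|u|\le|y|^\delta$ by \eqref{eq:int}. This gives $|f|>1$. So $|y|\le1$.

Suppose that $|u|<1$. Then $|P(y)|\le|u|^{r+1}<1$, so the residue of $y$ is one of the finitely many zeros $z\in V(\overline K)$ of $P$. Since $P$ is \'etale at $z$, we have $|y-z|=|P(y)|\le|u|^{r+1}$. Hence \eqref{eq:int} gives
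\[
|u^r+a_1(z)u^{r-1}+\dots+a_r(z)|\le|u|^{r+1}.
\]
But the coefficients on the left are constants, so the left side equals $|u|^j$ for some $j\le r$. This is a contradiction.
\end{proof}

\subsection{Detection on fields}

\begin{theorem}\label{thm:detect}
Let $F$ be an $\A^1$-invariant framed presheaf of abelian groups. If $F$ vanishes on all $G$-fields, then it vanishes on all local $G$-schemes.
\end{theorem}

\begin{proof}
We induct on the dimension $n$ of the local $G$-scheme $X$, for all $G$ and $F$ at once. The case $n=0$ is the hypothesis. By Lemma~\ref{lem:coord} and restriction to a subgroup, we may assume that $X=V^h_0$, where $V$ is an $n$-dimensional representation of $G$ over $K$. A section $s\in F(X)$ extends to an affine equivariant \'etale neighbourhood $y\colon(W,x)\to(V,0)$.

Call $w\in W$ \emph{good} if $s$ vanishes on $W^h_{Gw}$. Points which are not closed are good by induction. If $w$ is good, then $s$ vanishes on an \'etale $G$-scheme over $W$ which has an equivariant section over the orbit $Gw$. This section extends to a dense invariant open subset of the closure of $Gw$. By Hensel's lemma, all points of that subset are good. It follows that the closure of the set of bad points has no component of positive dimension. After shrinking $W$, we may therefore assume that all points other than $x$ are good, and that there is a map $f\colon W\to V$ as in Proposition~\ref{prop:noether}.

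As a finite map between smooth $K$-schemes of the same dimension, $f$ is syntomic. Its cotangent complex is $f^*\Omega_{V/K}\to\Omega_{W/K}$. Since $y$ is \'etale, both terms are equivariantly isomorphic to $V^\vee\otimes_K\OO_W$. So $f$ has a framing, and we obtain a transfer $f_*s\in F(V)$. By homotopy invariance $F(V)=F(\Spec K)=0$.

Now restrict to $V^h_0$. The scheme $W\times_VV^h_0$ is the disjoint union of the schemes $W^h_{Gw}$, as $Gw$ runs over the orbits in $f^{-1}(0)$. Hence $0=f_*s$ is the sum of the transfers of the restrictions of $s$ to these schemes. The terms with $w\ne x$ vanish. The remaining term is the transfer of $s|_X$ along the isomorphism $f\colon W^h_x\to V^h_0$, equipped with some framing. This framed correspondence is invertible, with inverse given by the opposite framing. Thus $s|_X=0$.
\end{proof}

\begin{theorem}[Homotopy invariance]\label{thm:hi}
If $F$ is an $\A^1$-invariant framed presheaf of spectra on $\Sm^G$, then $\LN F\simeq\Lm F$.
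\end{theorem}

\begin{proof}
Let $C$ be the cofibre of $F\to\Lm F$. By Lemma~\ref{lem:forget}, the $\pi_iC$ are $\A^1$-invariant framed presheaves. Let $x$ be a $G$-field and $x^*$ the functor \eqref{eq:x}. By Theorem~\ref{thm:triv}(1),
\[
x^*\Lm F\simeq\Lm x^*F\simeq\LN x^*F.
\]
Sheafification does not change sections over $\Spec K_0$, so $C(x)=0$. By Theorem~\ref{thm:detect}, all stalks of $C$ vanish.
\end{proof}

Applied to Eilenberg--Mac Lane spectra, this proves the framed case of Theorem~\ref{thm:intro2}(1).

\section{Geometric fixed points}\label{sec:phi}

Fix a normal subgroup $N$ and an affine $Y\in\Sm^G$. In this section $U$ denotes an affine smooth $\oG$-scheme, and presheaves are restricted to such $U$. This does not affect the associated sheaves on $\Sm^{\oG}$. An \emph{$\A^1$-equivalence} is a map inverted by $\LA$.

\subsection{Framed germs}

\begin{definition}
A \emph{germ} over $U$ is a $G$-scheme $Z$ over $U$ which is isomorphic to the henselization along $Z_1^N$ of an affine $G$-scheme $Z_1$, where $Z_1$ is quasi-finite and syntomic over $U$ and $Z_1^N$ is finite over $U$. Let $Q(U)$ be the space of triples $(Z,\tau,g)$ consisting of a germ, a framing, and a $G$-map $g\colon Z\to Y$. Pullback is base change followed by henselization.
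\end{definition}

Write $M$ for the restriction of $h^G(Y)$, so that $\pi_*[Y]=\Lm M^{\gp}$. Let $M'\subseteq M$ be the submonoid defined by $Z^N=\varnothing$. Henselization along $Z^N$ defines a map $M\to Q$ which sends $M'$ to the empty germ. Both $M$ and $Q$ are functorial in $Y_+$ and take sums to products, so this is a map of commutative monoids.

\begin{lemma}\label{lem:germ}
The map $M\to Q$ induces an equivalence $\pi_*(\tE_N\otimes[Y])\simeq\Lm Q^{\gp}$.
\end{lemma}

\begin{proof}
The presheaf $\EE\FF[N]$ is the colimit of all $X\in\Sm^G$ with $X^N=\varnothing$. The index category has finite sums, so it is sifted. The fibre of $\colim_Xh^G(X\times Y)(U)\to M(U)$ over $(Z,\tau,g)$ is the classifying space of the category of $G$-maps $Z\to X$. This category is empty if $Z^N\ne\varnothing$. Otherwise $Z$ embeds in $V-V^N$ for some representation $V$. The category is then nonempty and has binary products, so it is contractible. Thus the colimit is $M'$, and $\pi_*(\tE_N\otimes[Y])$ is the motivic localization of the cofibre of $M'^{\gp}\to M^{\gp}$.

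We compare this cofibre with $Q^{\gp}$ on stalks. The schemes $Z_1$ and $Y$ are finitely presented, and henselization and $K$-theory commute with filtered colimits of rings. So the stalks of $M$ and $Q$ are given by the same definitions over a local $\oG$-scheme $U$. Over such a $U$, a quasi-finite scheme $Z_1$ is the sum of finitely many finite local schemes and a scheme with empty closed fibres. If $Z_1^N$ is finite, the henselization along it is the sum of the finite local components which meet $Z_1^N$. Thus $Q(U)$ is the submonoid of $M(U)$ where every component of $Z$ meets $Z^N$, and $M(U)\simeq M'(U)\times Q(U)$.
\end{proof}

\subsection{Equations for germs}

\begin{definition}
For a representation $V$ of $G$ over $k$, let $Q_V(U)$ be the set of triples $(S,\varphi,g)$ of the following kind. The set $S\subseteq V^N\times U$ is closed, invariant, and finite over $U$. The $G$-maps $\varphi\colon(V\times U)^h_S\to V$ and $g\colon(V\times U)^h_S\to Y$ are defined on the henselization along $S$. We require that
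\begin{enumerate}
\item[(i)] the zero set of $\varphi$ on $(V^N\times U)^h_S$ is $S$, and
\item[(ii)] each geometric point of $S$ is an isolated zero of $\varphi$ in its fibre over $U$.
\end{enumerate}
\end{definition}

On a small affine \'etale neighbourhood of $S$, the zero scheme of $\varphi$ is quasi-finite over $U$ and its $N$-fixed locus is supported on $S$. It is cut out by $\dim V$ equations, so it is syntomic. Hence $Z=\varphi^{-1}(0)$ is a germ. Its cotangent complex is $V^\vee\otimes\OO_Z\to V^\vee\otimes\OO_Z$, which gives it a framing. The resulting maps $Q_V\to Q$ are compatible with the stabilization $\varphi\mapsto\varphi\times\id$, by additivity in $K$-theory.

When $N=1$ we have $Q=h^G(Y)$, and $Q_V$ is the equivariant form of Voevodsky's set of framed correspondences. In that case we denote it by $\mathrm{Fr}^G_V(Y)$.

\begin{lemma}\label{lem:eq}
The map $\colim_mQ_{m\rho}\to Q$ is an $\A^1$-equivalence.
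\end{lemma}

\begin{proof}
An \emph{embedding} of a germ $Z$ in $V$ is a $G$-map $i\colon Z\to V$ such that $Z^N\to V^N\times U$ is a closed immersion, with image $S$ say, and $Z\to(V\times U)^h_S$ is a closed immersion. Write $B\to A=B/J$ for the corresponding surjection of rings. Then $(B,J)$ is a henselian pair, $J/J^2$ is projective, and $\mathbb L_{Z/U}$ is the complex $J/J^2\to V^\vee\otimes A$.

Let $Q'_V$ classify points of $Q$ with an embedding in $V$. Let $Q''_V$ classify pairs $(Z,g)$ with an embedding in $V$ and an equivariant isomorphism $\theta\colon V^\vee\otimes A\cong J/J^2$. Since $\theta$ determines a framing, we have a factorization
\[
Q_V\to Q''_V\to Q'_V\to Q.
\]
Stabilization replaces $i$ by $(i,0)$ and $\theta$ by $\theta\oplus\id$. We show that each map is an $\A^1$-equivalence in the colimit over $V=m\rho$.

Colimits of presheaves are universal. So it suffices to fix a section of the target over $U$, and to show that the fibres over its pullbacks to $U\times\Delta^\bullet$ have contractible realization. We write $A_n$, $B_n$, $J_n$ for the objects over $U\times\Delta^n$. Note that any simplicial $k[\Delta^\bullet]$-module is contractible, since $\pi_0k[\Delta^\bullet]=0$.

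\emph{The map $Q_V\to Q''_V$.} Here we must choose an equivariant lift $\varphi\colon V^\vee\to J$ of $\theta$, and an equivariant extension of $g$ to $B$. Any lift generates $J$, by Nakayama's lemma. The lifts form a nonempty torsor under $(J_\bullet^2\otimes V)^G$, which is contractible.

To treat $g$, embed $Y$ in a representation $E$. The extensions of $g$ as a map to $E$ form a nonempty torsor under $(J_\bullet\otimes E)^G$. Choose an equivariant complement $\nu\subseteq Y\times E$ to the tangent bundle. The addition map $\nu\to E$ is \'etale along the zero section. As $(B_n,J_n)$ is henselian, an extension with values in $E$ lifts uniquely to a point of $\nu$ reducing to $(g,0)$. Projecting to $Y$ exhibits the extensions with values in $Y$ as a retract of a contractible simplicial set.

\emph{The map $Q''\to Q'$.} Let $\Lambda_n=A_n\rtimes G$ be the skew group ring. Equivariant vector bundles on $\Spec A_n$ are finitely generated projective $\Lambda_n$-modules, and $\rho^\vee\otimes A_n$ is free of rank one. The framing shows that $J/J^2$ and $V^\vee\otimes A$ are stably isomorphic. Since $\GL(\Lambda_0)\to\KK_1(\Lambda_0)$ is onto, after stabilization there is a $\theta$ over $U$ which induces the given framing. Using it as base point, we identify our fibre with the fibre of $\GL(\Lambda_n)\to\Omega\KK(\Lambda_n)$. This is $\Omega\mathcal A_n$, where $\mathcal A_n$ is the fibre of $B\GL(\Lambda_n)\to B\GL(\Lambda_n)^+$.

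The space $\mathcal A_n$ is acyclic, and its fundamental group is the Steinberg group of $\Lambda_n$ \cite[IV.1]{Wei}. So $|\mathcal A_\bullet|$ is acyclic. It is simply connected, because the element $x_{ij}(ta)$ over $\Delta^1$ joins the generator $x_{ij}(a)$ to $1$. Hence it is contractible. As each $\mathcal A_n$ is connected, $|\Omega\mathcal A_\bullet|\simeq\Omega|\mathcal A_\bullet|$ is contractible too.

\emph{The map $Q'\to Q$.} The fibre is the set of embeddings. There is an embedding $i_0$ in some $m\rho$, since $Z_1$ is affine of finite type. A pair $(i,i')$ is an embedding as soon as one of its entries is. So the homotopies $(i,ti_0)$ and $(ti,i_0)$ join the stabilization map $i\mapsto(i,0)$ to a constant map. The colimit is therefore contractible.
\end{proof}

\subsection{Contracting to the fixed locus}

Suppose now that $N$ acts trivially on $Y$. Write $V=V^N\oplus V'$, with coordinates $(x,y)$, and correspondingly $\varphi=(\varphi_0,\varphi')$. Equivariance forces $\varphi'(x,0)=0$. So there are maps
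\[
s\colon\mathrm{Fr}^{\oG}_{V^N}(Y)\rightleftarrows Q_V\colon r,\qquad rs=\id,
\]
where $s$ is stabilization by $V'$ and $r$ is restriction to $y=0$.

\begin{lemma}\label{lem:contract}
The maps $r$ and $s$ are $\A^1$-equivalences.
\end{lemma}

\begin{proof}
For a geometric point of $S$, let $(\OO,\mathfrak m)$ be the completed local ring of the fibre over $U$ at that point. Let $Q_V^m\subseteq Q_V$ be the subpresheaf on which the ideal $(\varphi)\subseteq\OO$ contains $(y)^m$ at every such point. The fibres of a quasi-finite morphism of finite type have bounded length, so $Q_V=\bigcup_{m\geq 1}Q^m_V$.

Fix $m$. By Lemma~\ref{lem:poly}, there is a homogeneous equivariant map $P_d\colon V'\to V'$ of degree $d>m$ whose only zero is the origin. For $(S,\varphi,g)\in Q^m_V(U)$, consider the following three families over $U\times\A^1$, all with support $S\times\A^1$:
\[
\begin{array}{lll}
\text{(I)}&\bigl(\varphi_0(x,y),\ \varphi'(x,y)+tP_d(y)\bigr),&g(x,y);\\[2pt]
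\text{(II)}&\bigl(\varphi_0(x,ty),\ \varphi'(x,ty)+P_d(y)\bigr),&g(x,ty);\\[2pt]
\text{(III)}&\bigl(\varphi_0(x,0),\ (1-t)y+tP_d(y)\bigr),&g(x,0).
\end{array}
\]
They are defined on the henselization, since $(x,y,t)\mapsto(x,ty)$ maps $S\times\A^1$ to $S$. Each restricts to $(\varphi_0(x,0),0)$ on $y=0$, so condition (i) holds. We check (ii) at a geometric point.

In (I), the coordinates of $P_d$ lie in $(y)^{m+1}\subseteq\mathfrak m\cdot(\varphi)$. By Nakayama's lemma, the new equations generate the same ideal as $\varphi$. In (II) with $t\ne0$, the substitution $y\mapsto t^{-1}y$ gives $(\varphi_0,\varphi'+t^{-d}P_d)$, which is of type (I). In (II) with $t=0$, and in (III), the first entry depends only on $x$ and the second only on $y$, and each has an isolated zero.

These homotopies are natural in $U$. Together they join the inclusion $Q_V^m\to Q_V$ to the restriction of $sr$. Every map from a finite complex to $(\LA Q_V)(U)$ factors through some $(\LA Q_V^m)(U)$, and so does every homotopy between such maps. It follows that $\LA r$ is injective on components and on all homotopy groups, at all base points. Since it has a section, it is an equivalence.
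\end{proof}

\begin{theorem}\label{thm:phi}
The functor $\tE_N\otimes\pi^*$ is a symmetric monoidal equivalence from $\E^{\oG}$ to the $\tE_N$-modules in $\E^G$. It induces an equivalence from $\Spt^{\oG,\fr}(k)$ to the $\tE_N$-modules in $\Spt^{G,\fr}(k)$, under which $\gamma^*$ for $\oG$ corresponds to $\gamma^*$ for $G$ on $\tE_N$-modules.
\end{theorem}

\begin{proof}
The right adjoint is $\pi_*$, which preserves colimits. So for full faithfulness it suffices to show that the unit $[Y]\to\pi_*(\tE_N\otimes\pi^*[Y])$ is an equivalence for affine $Y\in\Sm^{\oG}$. By Lemma~\ref{lem:germ}, the unit is obtained by applying $\Lm(-)^{\gp}$ to the bottom map of the square
\[
\begin{array}{ccc}
\colim_m\mathrm{Fr}^{\oG}_{m\rho_{\oG}}(Y)&\xrightarrow{\ s\ }&\colim_mQ_{m\rho_G}\\
\downarrow&&\downarrow\\
h^{\oG}(Y)&\longrightarrow&Q.
\end{array}
\]
The square commutes because stabilization does not change the framing. The vertical maps are $\A^1$-equivalences by Lemma~\ref{lem:eq}, applied to $(\oG,1)$ and to $(G,N)$. The top map is one by Lemma~\ref{lem:contract}. So the bottom map is an $\A^1$-equivalence of commutative monoids, and the unit is an equivalence.

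The $\tE_N$-modules in $\E^G$ are generated by the objects $\tE_N\otimes[X]$ with $X\in\Sm^G$. These are in the essential image by Theorem~\ref{thm:GH}(2). This proves the first statement.

Passing to modules over an idempotent algebra commutes with inverting an object, since both are base changes of presentably symmetric monoidal $\infty$-categories. By Theorem~\ref{thm:GH}(1), we have $\tE_N\otimes T^{\rho_G}\simeq\tE_N\otimes\pi^*T^{\rho_{\oG}}$. The second statement follows by inverting this object in the first statement and in Theorem~\ref{thm:GH}(2).
\end{proof}

\section{The cancellation theorem}\label{sec:can}

\subsection{The projection formula}

\begin{proposition}\label{prop:proj}
For every homomorphism $\phi\colon G\to G'$, all $A\in\E^{G'}$ and all $E\in\E^G$, the canonical map
\[
A\otimes\phi_*E\to\phi_*(\phi^*A\otimes E)
\]
is an equivalence.
\end{proposition}

\begin{proof}
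Call $E$ \emph{$\phi$-linear} if this holds for all $A$. The $\phi$-linear objects form a localizing subcategory, and it suffices to test on $A=[X]$. Suppose that $E$ is $\phi$-linear and $\psi$ is a further homomorphism. The projection map for $\psi\phi$ is the composite of those for $\psi$ and $\phi$, so
\begin{equation}\label{eq:23}
E\text{ is }\psi\phi\text{-linear}\iff\phi_*E\text{ is }\psi\text{-linear}.
\end{equation}
If $\phi$ is injective, the projection map for $A=[X]$ and $E=[Y]$ is the isomorphism $X\times(G'\times_GY)\cong G'\times_G(X\times Y)$. So the proposition holds for injections.

We now induct on $|G|$. By \eqref{eq:23}, we may assume that $\phi$ is a quotient map $\pi\colon G\to G/N$. Tensoring with the filtration of Theorem~\ref{thm:GH}(3) shows that $\E^G$ is generated, as a localizing subcategory, by objects of three kinds.

(a) \emph{Objects $\iota_*[Y]$, where $\iota$ is the inclusion of a proper subgroup.} Here $[Y]$ is $\iota$-linear, and it is $\pi\iota$-linear by induction. So $\iota_*[Y]$ is $\pi$-linear by \eqref{eq:23}.

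(b) \emph{$\tE_H$-modules $E$, where $1\ne H\le N$ is normal in $G$.} Let $p\colon G\to G/H$ be the quotient map. By Theorem~\ref{thm:phi}, $E\simeq\tE_H\otimes p^*B$ for some $B$. The composite
\[
A\otimes B\to A\otimes p_*E\to p_*\bigl(\tE_H\otimes p^*(A\otimes B)\bigr)
\]
is the unit for $A\otimes B$, and the first map comes from the unit for $B$. Both units are equivalences, so $E$ is $p$-linear. By induction $p_*E$ is linear for $G/H\to G/N$, and \eqref{eq:23} applies.

(c) \emph{Objects $[Y]$, where $N$ acts freely on $Y$.} Let $t_Y$ be the finite \'etale correspondence $Y/N\leftarrow Y=Y$. For $U\in\Sm^{\oG}$, composition with $t_Y$ is the map
\[
h^{\oG}(Y/N)(U)\to h^G(Y)(U),\qquad Z\mapsto Z\times_{Y/N}Y.
\]
It is an equivalence by descent along the $N$-torsor $Y\to Y/N$. Thus $t_Y$ is adjoint to an equivalence $[Y/N]\simeq\pi_*[Y]$. Since $t_{X\times Y}=\id_X\times t_Y$ for $X\in\Sm^{\oG}$, the object $[Y]$ is $\pi$-linear.
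\end{proof}

\subsection{Cancellation for framed transfers}

\begin{theorem}[Cancellation]\label{thm:can}
The stabilization functor $\E^G\to\Spt^{G,\fr}(k)$ is fully faithful. Hence so is $T^V\otimes-\colon\E^G\to\E^G$, for every representation $V$.
\end{theorem}

\begin{proof}
We first show that the unit $\eta\colon E\to\Omega_T(T\otimes E)$ is an equivalence. Apply Theorem~\ref{thm:detect} to the homotopy presheaves of its cofibre. It then suffices to show that $x^*\eta$ is an equivalence for each $G$-field $x$.

Each factor of $x^*=\xi^*\pi_*\iota^*$ commutes with $\Omega_T$. Each also commutes with $T\otimes-$: the functors $\xi^*$ and $\iota^*$ are symmetric monoidal, and for $\pi_*$ this is Proposition~\ref{prop:proj}. In each case the two exchange maps are mates. So $x^*\eta$ is the corresponding unit for $x^*E\in\E(K_0)$, which is an equivalence by Theorem~\ref{thm:triv}(2).

By \eqref{eq:TT}, the unit of the stabilization adjunction is $E\to\colim_n\Omega_T^n(T^{\otimes n}\otimes E)$, and this is now an equivalence. The last assertion follows because $T^V$ is invertible in $\Spt^{G,\fr}(k)$.
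\end{proof}

\subsection{Application to Bredon motivic cohomology}

Let $\Cor^G$ be the category of smooth $G$-schemes with morphisms the invariant finite correspondences $\Cor(X,Y)^G$. Let $\DM$ be the $\infty$-category of complexes of presheaves on $\Cor^G$ which are $\A^1$-invariant and satisfy Nisnevich descent. Sheafification is compatible with these transfers \cite[\S4]{HVO}. We write $\Z_{\mathrm{tr}}(Y)$ for the presheaf represented by $Y$.

\begin{theorem}\label{thm:bredon}
\begin{enumerate}
\item If $F$ is an $\A^1$-invariant presheaf of abelian groups on $\Cor^G$, then $H^n_{\mathrm{Nis}}(-,F)$ is $\A^1$-invariant for all $n$.
\item For every representation $V$, the functor $T^V\otimes-$ is fully faithful on $\DM$.
\end{enumerate}
In particular the objects $\LN\LA\Z_{\mathrm{tr}}(T^{n\rho})$ form an $\Omega_{T^\rho}$-spectrum, which represents Bredon motivic cohomology in $\Spt^G(k)$.
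\end{theorem}

\begin{proof}
The cycle attached to a framed correspondence \cite[\S5.3]{EHKSY} is invariant if the correspondence is equivariant. So there is a symmetric monoidal functor $\Corr(\Sm^G)\to\Cor^G$, and (1) is a case of Theorem~\ref{thm:hi}.

By Theorem~\ref{thm:bac}, every $T^V$ is invertible in $\DM[T^{-1}]$. As in Theorem~\ref{thm:can}, it is therefore enough to show that
\[
\Lm\Z_{\mathrm{tr}}(Y)\to\Omega_{\Gm}\Lm\Z_{\mathrm{tr}}(\Gm\wedge Y_+)
\]
is an equivalence on $G$-fields, where $\Gm$ has the trivial action. For an $\A^1$-invariant complex of presheaves with transfers over $K_0$, the functor $\Lm$ does not change sections over $\Spec K_0$ or $\mathbb G_{m,K_0}$ \cite[Lectures 13 and 22]{MVW}. Using \eqref{eq:x}, we are reduced to showing that
\[
\Sigma=\id_{\Gm}\otimes-\colon\ \Cor(X\times\Delta^\bullet,Y)^G\to\Cor\bigl(\Gm\wedge(X\times\Delta^\bullet)_+,\Gm\wedge Y_+\bigr)^G
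\]
is a quasi-isomorphism for all $X,Y\in\Sm^G$.

For this we use the operators of \cite[\S4]{Vcan}, as was done for $\Z/2$ in \cite{HVO}. Let $Z$ be a correspondence from $\Gm\wedge X_+$ to $\Gm\wedge Y_+$. For large $n$, intersecting with the divisor of $(t_1^{n+1}-1)/(t_1^{n+1}-t_2)$ on $\Gm\times\Gm$ and projecting gives $r_n(Z)\in\Cor(X,Y)$. Where defined, $r_n$ is additive, commutes with pullback in $X$, and satisfies $r_n(\Sigma Z')=Z'$ and $r_n(Z\otimes\id)=r_n(Z)\otimes\id$. It commutes with $G$, because $G$ acts trivially on $\Gm\times\Gm$. If $\Sigma Z'=dZ$, then $Z'=d\,r_n(Z)$ for large $n$. So $\Sigma$ is injective on homology.

The transposition of $\Gm\wedge\Gm$ is $\A^1$-homotopic to $-\id$ by a correspondence over $k$ \cite[\S4]{Vcan}. Composing with this homotopy on both sides gives an invariant homotopy, natural in $X$, from $\Sigma Z$ to its conjugate by the transposition. Applying $r_n$ in the first variable gives an invariant homotopy from $Z$ to $\Sigma r_n(Z)$. If $Z$ is a cycle of the normalized complex, this homotopy vanishes on all faces of the simplex. So $Z$ is homologous to $\Sigma r_n(Z)$, and $\Sigma$ is surjective on homology.
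\end{proof}

This completes the proof of Theorem~\ref{thm:intro2}.

\section{Recognizing equivariant infinite loop spaces}\label{sec:rec}

We first show that every motivic $G$-spectrum has a unique structure of framed transfers.

\begin{theorem}[Reconstruction]\label{thm:rec}
The functor $\gamma^*\colon\Spt^G(k)\to\Spt^{G,\fr}(k)$ is an equivalence of symmetric monoidal $\infty$-categories.
\end{theorem}

\begin{proof}
Since $\gamma_*$ is conservative, it suffices to show that the cofibre $C$ of the unit $E\to\gamma_*\gamma^*E$ vanishes for every $E$. We induct on $|G|$.

The restriction and twisting functors of \S\ref{sub:fun} are symmetric monoidal. By their formulas they also commute with $\Omega_{T^\rho}$. So on spectra they are computed levelwise, and they commute with both $\gamma^*$ and $\gamma_*$. By induction, $\iota^*C=0$ for every proper subgroup. By Theorem~\ref{thm:triv}(3), $\xi^*C=0$ for every $G$-torsor $\Xi\to\Spec K_0$.

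Consider a local $G$-scheme with free action. By Lemma~\ref{lem:coord} it is $G\times_HV^h_0$, where $V$ is a representation over a field $K$ on which $H$ acts faithfully. Then $V$ descends to a vector space $\overline V$ over $K_0=K^H$, and our scheme is $\overline V{}^h_0\times_{K_0}\Xi$ with $\Xi=G\times_H\Spec K$. Thus the stalks of the levels of $C$ on free $G$-schemes are stalks of the levels of the spectra $\xi^*C$, and they vanish. By Theorem~\ref{thm:GH}(4), $\EE\FF(G)_+\otimes C=0$.

Now let $N\ne1$ be normal. The functor $\gamma_*$ preserves colimits and commutes with tensoring by invertible objects. By Theorem~\ref{thm:GH}(1), it commutes with $\tE_N\otimes-$. So $\tE_N\otimes C$ is the cofibre of the unit of the induced adjunction on $\tE_N$-modules. By Theorem~\ref{thm:phi}, this is the adjunction $(\gamma^*,\gamma_*)$ for $G/N$. Hence $\tE_N\otimes C=0$ by induction.

We have shown that $C$ is annihilated by each quotient of the filtration in Theorem~\ref{thm:GH}(3), taken for the normal subgroup $G$. Therefore $C=0$.
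\end{proof}

Let $\Spt^G(k)^{\mathrm{eff}}$ be the localizing subcategory generated by the spectra $\Sigma^\infty X_+$ with $X\in\Sm^G$. Let $\Spt^G(k)^{\mathrm{veff}}$ be the subcategory which they generate under colimits and extensions.

\begin{theorem}[Equivariant recognition principle]\label{thm:main}
There are equivalences
\[
\Spt^G(k)^{\mathrm{eff}}\simeq\E^G,\qquad\Spt^G(k)^{\mathrm{veff}}\simeq\Spc^{G,\fr}(k)^{\gp},
\]
the second of which lifts $\Omega^\infty$. For every $Y\in\Sm^G$,
\[
\Omega^\infty\Sigma^\infty Y_+\simeq\LN\bigl(\LA h^G(Y)\bigr)^{\gp}.
\]
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:can} and~\ref{thm:rec}, the composite $\E^G\to\Spt^{G,\fr}(k)\simeq\Spt^G(k)$ is fully faithful. It preserves colimits and takes $[Y]$ to $\Sigma^\infty Y_+$. This gives the first equivalence. Its right adjoint takes a spectrum to its zeroth level, equipped with its transfers. So $\Omega^\infty\Sigma^\infty Y_+$ is the underlying space of $[Y]$. By Theorem~\ref{thm:hi}, $[Y]\simeq\LN\LA h^G(Y)^{\gp}$, and the formula follows.

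Let $\E^G_{\ge0}\subseteq\E^G$ consist of the objects with connective stalks. It contains the objects $[Y]$ and is closed under extensions. It is closed under colimits by Theorem~\ref{thm:hi}, since a colimit of $\A^1$-invariant presheaves of spectra is $\A^1$-invariant. Each $E\in\E^G_{\ge0}$ is the sheafification of its sectionwise connective cover, and that cover is a colimit of objects $h^G(Y)^{\gp}$. So $\E^G_{\ge0}$ is generated under colimits by the $[Y]$, and it corresponds to $\Spt^G(k)^{\mathrm{veff}}$.

Finally, a grouplike object $F$ of $\Spc^{G,\fr}(k)$ is the same thing as an $\A^1$-invariant framed presheaf of connective spectra whose underlying presheaf of spaces is a sheaf. Its sheafification as a presheaf of spectra lies in $\E^G_{\ge0}$ by Theorem~\ref{thm:hi}, and has underlying space $F$. This construction is inverse to the underlying space functor $\E^G_{\ge0}\to\Spc^{G,\fr}(k)^{\gp}$.
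\end{proof}

For affine $Y$, Lemma~\ref{lem:eq} with $N=1$ shows that $h^G(Y)$ may be replaced in this formula by the presheaf of sets $\colim_m\mathrm{Fr}^G_{m\rho}(Y)$. This is the equivariant form of the theorem of Garkusha and Panin.

Say that two framed finite syntomic $G$-schemes over $k$ are \emph{cobordant} if they are joined by a chain of framed finite syntomic $G$-schemes over $\A^1$.

\begin{corollary}\label{cor:segal}
The endomorphism ring $\pi_{0,0}^G(\mathbf 1_k)$ of the equivariant motivic sphere is the group completion of the semiring of cobordism classes of framed finite syntomic $G$-schemes over $k$.
\end{corollary}

\begin{proof}
Take $Y=\Spec k$ in Theorem~\ref{thm:main} and evaluate on $\Spec k$. This is a local $G$-scheme, so sheafification has no effect. Composition of correspondences corresponds to the product of schemes.
\end{proof}

\begin{thebibliography}{99}

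\bibitem{AGP} A. Ananyevskiy, G. Garkusha, I. Panin, \emph{Cancellation theorem for framed motives of algebraic varieties}, Adv. Math. 383 (2021).

\bibitem{Bac} T. Bachmann, \emph{Motivic spectral Mackey functors}, arXiv:2205.13926.

\bibitem{tD} T. tom Dieck, \emph{Orbittypen und \"aquivariante Homologie II}, Arch. Math. 26 (1975).

\bibitem{Dru} A. Druzhinin, \emph{Strict homotopy invariance via compactified homotopies and correspondences, and fibres of essentially smooth schemes over one-dimensional base schemes}, arXiv:2108.01006.

\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

\bibitem{GNP} G. Garkusha, A. Neshitov, I. Panin, \emph{Framed motives of relative motivic spheres}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{GP} G. Garkusha, I. Panin, \emph{Framed motives of algebraic varieties (after V. Voevodsky)}, J. Amer. Math. Soc. 34 (2021).

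\bibitem{GPhi} G. Garkusha, I. Panin, \emph{Homotopy invariant presheaves with framed transfers}, Camb. J. Math. 8 (2020).

\bibitem{GH} D. Gepner, J. Heller, \emph{The tom Dieck splitting theorem in equivariant motivic homotopy theory}, J. Inst. Math. Jussieu 22 (2023). Section numbers refer to the arXiv version.

\bibitem{GM} B. Guillou, J. P. May, \emph{Equivariant iterated loop space theory and permutative $G$-categories}, Algebr. Geom. Topol. 17 (2017).

\bibitem{HVO} J. Heller, M. Voineagu, P. A. {\O}stv{\ae}r, \emph{Equivariant cycles and cancellation for motivic cohomology}, Doc. Math. 20 (2015).

\bibitem{H6} M. Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. 305 (2017).

\bibitem{Hloc} M. Hoyois, \emph{The localization theorem for framed motivic spaces}, Compos. Math. 157 (2021).

\bibitem{MVW} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monographs 2, 2006.

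\bibitem{Seg} G. Segal, \emph{Equivariant stable homotopy theory}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2.

\bibitem{Vpst} V. Voevodsky, \emph{Cohomological theory of presheaves with transfers}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

\bibitem{Vnotes} V. Voevodsky, \emph{Notes on framed correspondences}, unpublished notes, 2001.

\bibitem{Vcan} V. Voevodsky, \emph{Cancellation theorem}, Doc. Math., Extra Volume Suslin (2010).

\bibitem{Wei} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, 2013.

\end{thebibliography}

\end{document}
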